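# Uniform exact null controllability of semi-discrete heat equations with measurable coefficients on arbitrary meshes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a mesh-independent observability inequality, without remainder, for the three-point discretization of $\partial_t-\partial_x(c\,\partial_x)+a$ on an interval. The real coefficients $c(t,x)$ and $a(t,x)$ are only bounded and measurable, with $c$ bounded below by a positive constant. The mesh need not be regular or quasi-uniform. The constant is $\exp\big(C(1+1/T+\|a\|_\infty^{1/2})\big)$, and both powers are optimal. We deduce the same result for the continuous equation, and null controllability in arbitrary time for nonlinearities of size $|y|\log^r|y|$ with $r<2$.

## 1. Introduction

### Setting

All functions are real-valued. Fix $0<c_0\le c_1$ and an open interval $\omega\subset(0,1)$ of length $d>0$. For a mesh $0=x_0<x_1<\dots<x_{N+1}=1$, put
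$$h=\max_i(x_{i+1}-x_i),\qquad m_i=\tfrac12(x_{i+1}-x_{i-1}).$$
We identify a vector $(u_i)_{0\le i\le N+1}$ with its continuous piecewise affine interpolant. A prime denotes $\partial_x$ and a dot denotes $\partial_t$. Let $H$ be the space of vectors with $u_0=u_{N+1}=0$, and set
$$\langle u,v\rangle=\sum_{i=1}^N m_iu_iv_i,\qquad \|u\|^2=\langle u,u\rangle,\qquad |u|_\omega=\sum_{x_i\in\omega}m_i|u_i|.$$
Let $c_{i+1/2}(t)\in[c_0,c_1]$ and $a_i(t)$ be bounded measurable functions. Define $(au)_i=a_iu_i$ and
$$(A(t)u)_i=-\frac1{m_i}\Big(c_{i+1/2}(t)\frac{u_{i+1}-u_i}{x_{i+1}-x_i}-c_{i-1/2}(t)\frac{u_i-u_{i-1}}{x_i-x_{i-1}}\Big).$$
Writing $c=c_{i+1/2}$ on the edge $(x_i,x_{i+1})$, we have $\langle Au,z\rangle=\int_0^1c\,u'z'\,dx$ for $u,z\in H$. We study
$$\dot u+A(t)u+a(t)u=0.\tag{1}$$

### Previous results

Nguyen [N] proved a Carleman estimate for this scheme when $c=c(x)$ is piecewise $C^1$. The mesh must be a smooth image of a uniform grid, uniform near the jump, with the jump at a node. The Carleman parameter is limited to $O(1/h)$, and the estimate contains terms at $t=0$ and $t=T$. It gives the relaxed observability inequality
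$$\|u(T)\|\le e^{C(1+1/T+T\|a\|_\infty+\|a\|_\infty^{2/3})}\|u\|_{L^2((0,T)\times\omega)}+e^{-C'/h+T\|a\|_\infty}\|u(0)\|\tag{2}$$
for $h\lesssim(1+1/T+\|a\|_\infty^{2/3})^{-1}$. The state can therefore be driven to size $e^{-C/h}$, also in the presence of nonlinearities of size $|y|\log^r|y|$ with $r<3/2$.

For smooth coefficients, such relaxed results are due to Boyer, Hubert and Le Rousseau [BHL] and Boyer and Le Rousseau [BL]. The recent fully discrete estimates of Lü and Wang [LW] allow graded meshes and also have a remainder. Uniform exact null controllability was proved by López and Zuazua [LZ] for constant coefficients on uniform meshes. Allonsius, Boyer and Morancey [ABM] developed this spectral approach for time-independent coefficients, under regularity assumptions on the coefficients and the mesh.

For the continuous equation, the best results I know are the following.

* Null controllability holds for $c=c(x)$ of bounded variation [FZ2], with Carleman estimates that allow bounded $a(t,x)$ [LR]. Alessandrini and Escauriaza [AE] allow measurable coefficients, provided all of them are independent of time.
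* For $c=1$ and bounded $a(t,x)$, the best bound on the cost has the power $\|a\|_\infty^{2/3}$ [FZ1]. In one dimension the power $1/2$ is known for $a=a(x)$; see Zhu and Zhuge [ZZ]. X. Zhu [Zh] recently obtained observability from measurable sets for $c=1$ and bounded $a(t,x)$.
* For $c=1$, semilinear null controllability holds in arbitrary time for $r<3/2$ and can fail for $r>2$ [FZ1]. Le Balc'h [LB] reached $r<2$ in large time, under sign conditions on the nonlinearity.

### New results

**Theorem 1.** There is $C=C(c_0,c_1,d)$ with the following property. Take any mesh with $h\le d/4$, any coefficients as above and any $T>0$, and set
$$C_{\rm obs}=\exp\big(C(1+1/T+\|a\|_\infty^{1/2})\big).$$
Then every solution of (1) satisfies
$$\|u(T)\|\le C_{\rm obs}\int_0^T|u(t)|_\omega\,dt.\tag{3}$$
For every $y^0\in H$ there is a control $f$ with $\|f\|_\infty\le C_{\rm obs}\|y^0\|$ such that the solution of
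$$\dot y+Ay+ay=\mathbf 1_\omega f,\qquad y(0)=y^0,$$
satisfies $y(T)=0$.

Compared with (2), the remainder disappears, and so do all regularity assumptions on $c$ and on the mesh. The mesh size is no longer tied to $T$ or $a$. The power $2/3$ becomes $1/2$, and the observation is in $L^1$.

In place of the Carleman estimate of [N] we obtain the following weighted inequality. It has no endpoint terms and no upper bound on the parameter.

**Corollary 2.** There is $s_0=s_0(c_0,c_1,d)$ such that, for $h\le d/4$, $T\le1$, all $s\ge s_0$ and all Lipschitz $u:[0,T]\to H$,
$$\sup_{0<t\le T}e^{-3s/t}\|u(t)\|\le\int_0^Te^{-s/t}\big(\|\dot u+Au\|+|u|_\omega\big)\,dt.$$

These weights depend only on time and differ on the two sides. I do not claim the space-weighted inequality of [N] for measurable $c$. The observability and controllability theorems for which it was designed are all strengthened here by a different method.

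**Theorem 3.** Let $c,a\in L^\infty((0,T)\times(0,1))$ with $c_0\le c\le c_1$. For every $y^0\in L^2(0,1)$ there is $f$ with $\|f\|_\infty\le C_{\rm obs}\|y^0\|_{L^2}$ such that the weak solution of
$$\partial_ty-\partial_x(c\,\partial_xy)+ay=\mathbf 1_\omega f,\qquad y|_{x=0,1}=0,\qquad y(0)=y^0,$$
satisfies $y(T)=0$.

**Theorem 4.** There is $\varepsilon_0=\varepsilon_0(c_0,c_1,d)>0$ with the following property. Let $g$ be locally Lipschitz with
$$\limsup_{|s|\to\infty}\frac{|g(s)|}{\log^2|s|}<\varepsilon_0,$$
and let $T,R_0>0$. For every mesh with $h\le d/4$ and every $y^0\in H$ with $\|y^0\|\le R_0$, there is $f$ such that the solution of
$$\dot y+Ay+g(y)y=\mathbf 1_\omega f,\qquad y(0)=y^0,$$
exists on $[0,T]$ and satisfies $y(T)=0$. Moreover $\|f\|_\infty\le C'\|y^0\|$, with $C'=C'(c_0,c_1,d,g,T,R_0)$.

The continuous semilinear equation, with $c$ as in Theorem 3, is likewise null controllable in every time $T>0$ from every $y^0\in L^\infty(0,1)$.

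To my knowledge, the cost in Theorem 3 and the range $3/2<r<2$ in Theorem 4 are new even for the continuous equation with $c=1$. Optimality is discussed in Section 7.

### Method

We add a fixed oscillating profile $\gamma$ to $2^ku$ and measure how well the sum fits a sign pattern with few switches. This gives a nonnegative functional that is almost decreasing in time, with errors that are summable over $k$.

The functional is not too large, because solutions quickly approach the set of vectors with few sign changes. On the other hand, it decreases very fast whenever $u$ is much smaller on $\omega$ than elsewhere. So this can happen only for a small fraction of the time.

The decrease of the number of sign changes goes back to Sturm; for tridiagonal systems see [S]. Lemma 6 uses an idea of Gantmacher and Krein [GK]. A related decay estimate, for subspaces transported by the flow, appears in [Zh]. The summation over levels is in the spirit of the logarithmic estimates of Nash and Moser. The final telescoping argument is that of Miller [M2].

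Until Section 6, constants depend only on $c_0,c_1,d$.

## 2. A penalized count of sign changes

Fix $\kappa>0$ and a vector $\gamma=(\gamma_i)_{0\le i\le N+1}$, which need not vanish at the boundary. A *pattern* is a vector $\sigma\in\{\pm1\}^{N+2}$. It is *admissible* if $\sigma_i\gamma_i\ge0$ for $i=0$ and $i=N+1$. Its number of *switches* is
$$S(\sigma)=\#\{i:\sigma_i\ne\sigma_{i+1}\}.$$

Given $v\in H$, put $w=v+\gamma$. Call the node $i$ *wrong* if $\sigma_iw_i<0$. For admissible patterns, boundary nodes are never wrong. Define
$$Z_{\gamma,\kappa}(v)=\min_{\sigma\text{ admissible}}\Big(\sum_{i\text{ wrong}}m_iw_i^2+\kappa S(\sigma)\Big).\tag{4}$$

Every minimizer satisfies
$$i\text{ wrong}\quad\Longrightarrow\quad\sigma_{i-1}=\sigma_i=\sigma_{i+1}.\tag{5}$$
Indeed, otherwise flipping $\sigma_i$ would strictly decrease the sum in (4) without increasing $S$.

To a minimizer we associate the set
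$$G=\bigcup_{i:\ \sigma_i=\sigma_{i+1}}\{x\in(x_i,x_{i+1}):\sigma_iw(x)<0\}.$$

**Lemma 5.** Let $v$ solve (1). Then $t\mapsto Z_{\gamma,\kappa}(v(t))$ is locally Lipschitz. For almost every $t$, and for every minimizer at time $t$,
$$-\frac12\frac d{dt}Z_{\gamma,\kappa}(v)=\int_Gc\,v'(v'+\gamma')\,dx+\sum_{i\text{ wrong}}m_ia_iv_i(v_i+\gamma_i).\tag{6}$$

*Proof.* Let $Z^\sigma(v)$ be the expression minimized in (4). It is a $C^1$ function of $v$. Its gradient is $2z$, where $z\in H$ equals $w$ at wrong nodes and $0$ at the other nodes. The admissible patterns form a finite set independent of $t$, which gives the Lipschitz property.

Take an interior time $t$ at which (1) holds and $Z_{\gamma,\kappa}(v(\cdot))$ is differentiable. If $\sigma$ is a minimizer at $t$, the nonnegative function $Z^\sigma(v(\cdot))-Z_{\gamma,\kappa}(v(\cdot))$ vanishes at $t$, and hence so does its derivative. Thus
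$$-\frac12\frac d{dt}Z_{\gamma,\kappa}(v)=\int_0^1c\,v'z'\,dx+\langle av,z\rangle.$$

On an edge with a switch, (5) gives $z_i=z_{i+1}=0$. On an edge without a switch,
$$z_{i+1}-z_i=\int_{x_i}^{x_{i+1}}\mathbf 1_{\{\sigma_iw<0\}}\,w'\,dx.$$
Since $cv'$ is constant on each edge, (6) follows. ∎

Let $\mathcal C_n$ be the closed set of all $v\in H$ for which some pattern satisfies $S(\sigma)\le n$ and $\sigma_iv_i\ge0$ for all $i$. Equivalently, $v$ has no subsequence of $n+2$ entries with strictly alternating signs.

**Lemma 6.** If $a\ge0$, every solution of (1) satisfies
$$\operatorname{dist}(u(t),\mathcal C_n)\le e^{-c_0n^2t}\|u(0)\|\qquad(n\ge1,\ t>0).$$

*Proof.* We may assume $n\le N$, since otherwise $\mathcal C_n=H$. Let $U$ be the map $u(0)\mapsto u(t)$, with singular values $s_1\ge\dots\ge s_N>0$.

*Step 1: singular values.* The vectors whose interpolants vanish at $1/k,\dots,(k-1)/k$ form a subspace of $H$ of codimension at most $k-1$. On this subspace,
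$$\int_0^1|v'|^2\ge\pi^2k^2\int_0^1v^2\ge\frac{\pi^2k^2}3\|v\|^2.$$
The last inequality follows edge by edge from $p^2+pq+q^2\ge(p^2+q^2)/2$. By the min–max principle, the $k$-th eigenvalue of $A+a$ is at least $3c_0k^2$ at each time.

Consider the volume spanned by $n$ independent solutions. Its logarithmic derivative is minus the trace of the compression of $A+a$ to their span. This trace is at least the sum of the $n$ lowest eigenvalues, hence at least $c_0n^3$. Starting from the first $n$ right singular vectors, we get $s_1\cdots s_n\le e^{-c_0n^3t}$. Therefore
$$s_n\le e^{-c_0n^2t}.$$

*Step 2: invariance.* A vector $v$ lies in $\mathcal C_n$ if and only if $Z_{0,\kappa}(v)\le n\kappa$ for all $\kappa>0$. For the "if" part, note that minimizers have no wrong nodes when $\kappa$ is small. By (6), $Z_{0,\kappa}$ is nonincreasing along solutions, so $U\mathcal C_n\subset\mathcal C_n$.

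The adjoint $U^*$ is the solution map for the time-reversed coefficients. Hence $B=UU^*$ also preserves $\mathcal C_n$.

*Step 3: the leading eigenspace.* Let $F$ be the spectral subspace of $B$ for the eigenvalues greater than $s_n^2$. Let $\Pi$ be the orthogonal projection onto $F$, and let $p=\dim F<n$. Since $\|(I-\Pi)U\|\le s_n$, it suffices to show that $F\subset\mathcal C_n$. We may assume $p\ge1$.

The $N\times p$ matrices whose $p\times p$ minors are all positive form an open set, which is nonempty by the Vandermonde example. We can therefore choose one whose column space $X$ is mapped bijectively onto $F$ by $\Pi$.

No $v\in X$ alternates strictly at $p+1$ indices. Otherwise, append $v$ to the matrix and expand the corresponding minor of order $p+1$ along $v$. This minor vanishes, yet all terms of the expansion have the same strict sign. Thus $X\subset\mathcal C_n$.

Given $\varphi\in F$, choose $e_k\in X$ with $\Pi e_k=B^{-k}\varphi$. Then $B^ke_k\in\mathcal C_n$, and
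$$\|B^ke_k-\varphi\|=\|B^k(I-\Pi)e_k\|=O\big((s_n/s_p)^{2k}\big)\to0.$$
Since $\mathcal C_n$ is closed, $\varphi\in\mathcal C_n$. ∎

## 3. Smallness on $\omega$ forces dissipation

### Blocks and profiles

Fix $0<\ell\le d/10$. No relation between $\ell$ and $h$ is assumed.

Let $b_0$ be the leftmost node in $\omega$. As long as $b_j<1$, let $b_{j+1}$ be the first node that is at least $\min\{b_j+\ell,1\}$. The process ends with $b_J=1$. Put $I_j=[b_j,b_{j+1}]$ and $\ell_j=|I_j|$. Then:

* $\ell_j\ge\ell$ for $j\le J-2$, so $J\le1+1/\ell$;
* no node lies strictly between $b_j+\ell$ and $b_{j+1}$;
* $[b_0,b_2]\subset\omega$, because $b_2\le\inf\omega+3h+2\ell<\sup\omega$.

For $2\le j<J$ define
$$\delta_j=\Big(\frac{\ell}{\ell_{j-1}+\ell_j}\Big)^{1/2}\in[\sqrt\ell,1].$$
For $r\in\{0,1,2,3\}$ define the profile $\gamma^r$ by its nodal values
$$\gamma^r_i=\min\Big\{4,\ \min_{\substack{2\le j<J\\ j\equiv r\ (\mathrm{mod}\ 4)}}\Big(-\delta_j+\frac5\ell\operatorname{dist}(x_i,I_j)\Big)\Big\},$$
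where an empty minimum is $+\infty$. Then
$$|\gamma^r|\le4,\qquad|(\gamma^r)'|\le5/\ell.\tag{7}$$
Blocks whose indices differ by at least two are at distance at least $\ell$. Hence, for $2\le j<J$ with $j\equiv r\pmod 4$,
$$\gamma^r=4\ \text{ on }I_{j-2},\qquad\gamma^r\ge-\delta_j\ \text{ on }I_{j-1},\qquad\gamma^r=-\delta_j\ \text{ on }I_j.\tag{8}$$

From now on $\kappa=5\ell$ and $Z_r=Z_{\gamma^r,5\ell}$. The next lemma shows that the first rise of $v$ to the right of $\omega$ always contributes to the integral in (6).

**Lemma 7.** Let $2\le j<J$, $r\equiv j\pmod4$ and $\delta=\delta_j$. Suppose that $v\in H$ and $\xi\in I_j$ satisfy
$$|v|\le\delta/2\ \text{ on }[b_0,b_j],\qquad|v|<2\delta\ \text{ on }[b_0,\xi),\qquad v(\xi)=2\delta.$$
Then, for every minimizer of $Z_r(v)$, there is an open interval $W\subset(b_j,\xi)$, contained in $G$ up to finitely many points, such that
$$\frac\delta2<v<2\delta\ \text{ on }W,\qquad\int_W|v'|^2\ge\frac{\delta^2}{4|W|}.$$

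*Proof.* On $I_j$ we have $w=v-\delta$. Choose $q$ with $x_{q-1}<\xi\le x_q$. This edge lies in $I_j$ and $v$ increases on it, so $w_q\ge\delta>0$.

*Case 1: $\sigma_q=-1$.* Let $\zeta\in(b_j,\xi)$ be the last point before $\xi$ at which $v=\delta$, and set $W=(\zeta,\xi)$. Then $w>0$ on $(\zeta,x_q]$.

The node $q$ is wrong, so $\sigma_{q-1}=-1$ by (5). If $x_{q-1}>\zeta$, that node is also wrong, and we repeat the argument. Thus $\sigma=-1$ at both ends of every edge meeting $W$. Hence $W\subset G$ up to nodes.

*Case 2: $\sigma_q=+1$.* First, some node $x_p\in I_{j-2}$ has $\sigma_p=+1$. Indeed, the nodes of $I_{j-2}$ are interior nodes of total mass at least $\ell$, and $w\ge7/2$ there. If they all had sign $-1$, flipping them would save at least $49\ell/4$ and cost at most $2\kappa=10\ell$.

Next, $\sigma_i=+1$ for all $p\le i\le q$. Otherwise, reset all these signs to $+1$. This removes at least two switches and so saves at least $10\ell$. By (8), the nodes that become wrong lie in $(b_{j-1},\xi)$ and satisfy $-3\delta\le w_i<0$. Their total mass is at most $\ell_{j-1}+\ell_j$. They therefore cost at most
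$$9\delta^2(\ell_{j-1}+\ell_j)=9\ell,$$
which contradicts minimality.

Let $\zeta_1$ be the first point after $b_j$ at which $v=\delta$. Let $\zeta_0$ be the last point of $[b_j,\zeta_1)$ at which $v=\delta/2$. On $W=(\zeta_0,\zeta_1)$ we have $w<0$, so $W\subset G$ up to nodes.

In both cases $\delta/2<v<2\delta$ on $W$, and $v$ increases by at least $\delta/2$ across $W$. The Cauchy–Schwarz inequality finishes the proof. ∎

### Summation over levels

Let $\nu\ge16/\ell$ be an integer. Put $\alpha=2^{-\nu}$ and $\beta=e^{-1/\ell}$, so that $\alpha<\beta\le\sqrt\ell$. For a solution $u$ of (1), define
$$\mathcal Z(t)=\sum_{k=0}^{\nu}\sum_{r=0}^3\sum_\pm Z_r(\pm2^ku(t))\ge0$$
and
$$E=\Big\{t:\ \max_{[b_0,b_2]}|u(t)|\le\alpha,\quad\max_{[b_0,1]}|u(t)|\ge\beta\Big\}.$$

**Proposition 8.** If $0\le a\le\ell^{-2}$, then for almost every $t$,
$$\frac12\dot{\mathcal Z}(t)\le\frac{400c_1+256}{\ell^2}-\frac{c_0\nu^2}{128}\,\mathbf 1_E(t).\tag{9}$$

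*Proof.* Fix a time at which (6) holds for every term of $\mathcal Z$, and fix one minimizer for each term.

*Step 1: the negative contributions.* For real $p,q$ put $\psi(p,q)=|p||q|\mathbf 1_{\{|p|<|q|\}}$. Then
$$p(p+q)\ge-\psi(p,q),\qquad\sum_{k\in\mathbb Z}\psi(2^kp,q)\le2q^2,$$
the second bound being a geometric series. Apply this pointwise to both terms of (6), and use (7). For each of the eight choices of $(r,\pm)$, the negative contributions summed over $k$ are at most $(50c_1+32)\ell^{-2}$ in absolute value.

This proves (9) for $t\notin E$. For $t\in E$, it remains to find positive contributions of total size at least $c_0\nu^2/128$.

*Step 2: active pairs.* Let $t\in E$. For $x\ge b_0$ put
$$M(x)=\max_{[b_0,x]}|u(t)|,\qquad\widetilde M(x)=\min\{\beta,\max\{\alpha,M(x)\}\}.$$
Thus $\widetilde M(b_2)=\alpha$ and $\widetilde M(1)=\beta$. Let $b_j^*=\min\{b_j+2\ell,b_{j+1}\}$. Call a pair $(j,k)$, with $2\le j<J$ and $k\in\mathbb Z$, *active* if
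$$\frac{2\widetilde M(b_j)}{\delta_j}\le2^{-k}\le\frac{\widetilde M(b_j^*)}{2\delta_j}.$$
For an active pair we have $\alpha\le2^{-k}\le\beta/\sqrt\ell\le1$, so $0\le k\le\nu$.

We now count these pairs. If $\ell_j>2\ell$, then $u$ is affine on $[b_j+\ell,b_{j+1}]$, with slope at most $2M(b_j^*)/\ell$ in absolute value. If $\ell_j\le2\ell$, then $b_j^*=b_{j+1}$. In either case,
$$M(b_{j+1})\le(1+2\ell_j/\ell)M(b_j^*)\le2^{3\ell_j/\ell}M(b_j^*).$$
The same inequality follows for $\widetilde M$.

For fixed $j$, at least $\log_2\big(\widetilde M(b_j^*)/\widetilde M(b_j)\big)-3$ values of $k$ are active. The total number $P$ of active pairs therefore satisfies
$$P\ge\sum_{j=2}^{J-1}\Big(\log_2\frac{\widetilde M(b_{j+1})}{\widetilde M(b_j)}-\frac{3\ell_j}\ell-3\Big)\ge\log_2\frac\beta\alpha-\frac6\ell\ge\nu-\frac8\ell\ge\frac\nu2.\tag{10}$$

*Step 3: the positive contributions.* Let $(j,k)$ be active. Then $\widetilde M(b_j)<\widetilde M(b_j^*)$, which implies
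$$M(b_j)\le\widetilde M(b_j),\qquad M(b_j^*)\ge\widetilde M(b_j^*).$$
So one of the two vectors $v=\pm2^ku$ satisfies the hypotheses of Lemma 7, with $\xi\le b_j^*$. Let $W_{jk}\subset(b_j,b_j^*)$ be the resulting interval.

By (8), the relevant profile is constant on $W_{jk}$. This interval therefore contributes at least $c_0\delta_j^2/(4|W_{jk}|)$ to the integral in (6). Nothing is counted twice: different $k$ belong to different terms of $\mathcal Z$, and different $j$ give disjoint intervals.

On $W_{jk}$ we have $\delta_j/2<2^k|u|<2\delta_j$. For fixed $j$, each point thus lies in at most two of these intervals, so $\sum_k|W_{jk}|\le4\ell$. It follows that
$$\sum_{(j,k)\text{ active}}\frac{|W_{jk}|}{\delta_j^2}\le4\sum_{j=2}^{J-1}(\ell_{j-1}+\ell_j)\le8.$$
By Cauchy–Schwarz and (10),
$$\sum_{(j,k)\text{ active}}\frac{c_0\delta_j^2}{4|W_{jk}|}\ge\frac{c_0P^2}{32}\ge\frac{c_0\nu^2}{128}.\qquad∎$$

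## 4. An inequality on one time step

**Proposition 9.** There is $C_*\ge1$ such that, if $h\le d/4$, $0<\ell\le d/10$ and $0\le a\le\ell^{-2}$, every solution of (1) satisfies
$$\|u(\ell)\|\le e^{C_*/\ell}\int_0^\ell|u(t)|_\omega\,dt+e^{-1/\ell}\|u(0)\|.\tag{11}$$

*Proof.* We may assume $\|u(0)\|=1$ and $\|u(\ell)\|\ge\beta=e^{-1/\ell}$. The energy identity gives
$$\beta\le\|u(t)\|\le1\quad(0\le t\le\ell),\qquad\int_0^\ell\|u'\|_{L^2}^2\,dt\le\frac1{2c_0}.\tag{12}$$
Let $K\ge16$ be a constant to be chosen, and put
$$\nu=\lceil K/\ell\rceil,\qquad\alpha=2^{-\nu},\qquad n=\Big\lceil\sqrt{2\nu/(c_0\ell)}\Big\rceil.$$
In Steps 1 and 2, the constants $C$ do not depend on $K$. In particular $n\ell\le C\sqrt K$.

*Step 1: the size of $\mathcal Z(\ell/2)$.* Lemma 6 gives $\varphi\in\mathcal C_n$ with $\|u(\ell/2)-\varphi\|\le2^{-\nu}$. Consider $v=\pm2^ku(\ell/2)$ with $0\le k\le\nu$, and $w=v+\gamma^r$.

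Take a pattern for $\pm\varphi$ with at most $n$ switches. Adjusting its boundary signs makes it admissible and adds at most two switches. At each wrong node we have $|w_i|\le|w_i\mp2^k\varphi_i|$. Hence
$$Z_r(v)\le(1+4)^2+5\ell(n+2)\le C\sqrt K.$$
Summing the $8(\nu+1)$ terms gives $\mathcal Z(\ell/2)\le CK^{3/2}/\ell$.

*Step 2: $u$ is often not small on $\omega$.* Integrate (9) over $(\ell/2,\ell)$ and use $\mathcal Z(\ell)\ge0$. This gives
$$\frac{c_0K^2}{128\,\ell^2}\,\big|E\cap(\ell/2,\ell)\big|\le\frac{CK^{3/2}}\ell.$$
Fix $K=K(c_0,c_1,d)$ so large that $|E\cap(\ell/2,\ell)|\le\ell/8$. The same bound holds for the set $E'$ defined in the same way after the reflection $x\mapsto1-x$.

Let $\omega_h$ be the convex hull of the nodes in $\omega$. Its length is at least $d-2h\ge d/2$. By (12), $\max_{[0,1]}|u(t)|\ge\beta$, so every time at which $\max_{\omega_h}|u(t)|\le\alpha$ belongs to $E\cup E'$. Consequently,
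$$\max_{\omega_h}|u(t)|>\alpha$$
on a subset of $(\ell/2,\ell)$ of measure at least $\ell/4$.

*Step 3: passing to the $L^1$ norm.* By (12), we have $\|u'\|_{L^2}^2\le4/(c_0\ell)$ outside a set of times of measure at most $\ell/8$. This bound and the conclusion of Step 2 therefore hold together on a set of measure at least $\ell/8$.

At such a time, the inequality $|u(x)-u(\tilde x)|\le\|u'\|_{L^2}|x-\tilde x|^{1/2}$ shows that $|u|\ge\alpha/2$ on a subinterval of $\omega_h$ of length at least $\min\{d/4,\,c_0\ell\alpha^2/16\}$. Also $|u|_\omega\ge\int_{\omega_h}|u|\,dx$, since $|u|$ is convex on each edge. Thus
$$\int_0^\ell|u|_\omega\,dt\ge\frac{\ell\alpha}{16}\min\Big\{\frac d4,\frac{c_0\ell\alpha^2}{16}\Big\}\ge e^{-C_*/\ell}$$
for a suitable $C_*$, because $\alpha\ge2^{-2K/\ell}$. Since $\|u(\ell)\|\le1$, this proves (11). ∎

Inequality (11) holds for arbitrarily small $\ell$ on a fixed mesh. This is what allows us to remove the remainder.

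## 5. The linear results

### Proof of Theorem 1

Let $\mu=\|a\|_\infty$. The function $\tilde u=e^{\mu(T-t)}u$ solves (1) with potential $a+\mu\in[0,2\mu]$. Put
$$\tau_0=\min\Big\{\frac d{10},\frac T{C_*+1},\frac1{\sqrt{1+2\mu}}\Big\},\qquad\tau_k=\tau_0\Big(\frac{C_*}{C_*+1}\Big)^k.$$
Set $t_0=T$ and $t_{k+1}=t_k-\tau_k$. These times decrease to $T-(C_*+1)\tau_0\ge0$.

Apply Proposition 9 on $[t_{k+1},t_k]$ with $\ell=\tau_k$. Since $(C_*+1)/\tau_k=C_*/\tau_{k+1}$, we get
$$e^{-C_*/\tau_k}\|\tilde u(t_k)\|-e^{-C_*/\tau_{k+1}}\|\tilde u(t_{k+1})\|\le\int_{t_{k+1}}^{t_k}|\tilde u|_\omega\,dt.$$
Sum over $k$. As $\tilde u$ is bounded and $\tau_k\to0$,
$$\|u(T)\|\le\exp\Big(\frac{C_*}{\tau_0}+(C_*+1)\mu\tau_0\Big)\int_0^T|u|_\omega\,dt.$$
Since $\mu\tau_0\le\sqrt\mu$, this proves (3).

Now let $q$ solve $-\dot q+Aq+aq=0$. By (3) and time reversal,
$$\|q(0)\|\le C_{\rm obs}\int_0^T|q|_\omega\,dt.$$
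The linear form $\mathbf 1_\omega q\mapsto-\langle y^0,q(0)\rangle$ is therefore well defined, with norm at most $C_{\rm obs}\|y^0\|$ for the $L^1$ norm. By the Hahn–Banach theorem, it is represented by some $f$ with $\|f\|_\infty\le C_{\rm obs}\|y^0\|$. For this control,
$$\langle y(T),q(T)\rangle=\langle y^0,q(0)\rangle+\int_0^T\langle\mathbf 1_\omega f,q\rangle\,dt=0$$
for every $q(T)\in H$. Hence $y(T)=0$. ∎

### Proof of Corollary 2

Put $F=\dot u+Au$ and fix $t\in(0,T]$. On $[t/2,t]$ write $u=u^{(1)}+u^{(2)}$, where $u^{(1)}$ solves (1) with $a=0$ and $u^{(2)}(t/2)=0$. Duhamel's formula gives
$$|u^{(2)}|_\omega\le\|u^{(2)}\|\le\int_{t/2}^t\|F\|\,d\tau.$$
Apply Theorem 1 to $u^{(1)}$. With $s_0=3C+1$ we obtain
$$\|u(t)\|\le e^{s_0/t}\int_{t/2}^t\big(\|F\|+|u|_\omega\big)\,d\tau.$$
It remains to note that $e^{(s_0-3s)/t}\le e^{-2s/t}\le e^{-s/\tau}$ for $s\ge s_0$ and $\tau\ge t/2$. ∎

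### Proof of Theorem 3

Use uniform meshes with $h\to0$. Let $c_{i+1/2}(t)$ be the mean of $c(t,\cdot)$ on $(x_i,x_{i+1})$. Let $a_i(t)$ and $y^0_i$ be the means of $a(t,\cdot)$ and $y^0$ on the cell $(x_i-h/2,x_i+h/2)$.

Theorem 1 gives controls $f_h$, supported on the nodes in $\omega$, and states $y_h$ with
$$y_h(T)=0,\qquad\|f_h\|_\infty\le C_{\rm obs}\|y^0\|_{L^2}.$$
By the energy estimate, $y_h$ is bounded in $L^2(0,T;H_0^1)$.

For $v\in H$, let $\bar v$ equal $v_i$ on the $i$-th cell and $0$ on the two boundary half-cells. Then $\|\bar v-v\|_{L^2}\le h\|v'\|_{L^2}$. Along a subsequence, $y_h\rightharpoonup y$ in $L^2(0,T;H^1_0)$, $\bar y_h\rightharpoonup y$ in $L^2$, and $\bar f_h\to f$ weakly-$*$ in $L^\infty$. The limit $f$ vanishes almost everywhere outside $\omega$ and satisfies the required bound.

Let $\phi\in C^\infty([0,T]\times[0,1])$ vanish at $x=0,1$, and let $\phi_h$ be its nodal interpolant. By our choice of means, the scheme gives the following exact identity with the original $c$, $a$ and $y^0$:
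$$\iint\big(-\bar y_h\,\partial_t\bar\phi_h+c\,y_h'\phi_h'+a\,\bar y_h\bar\phi_h\big)=\int_0^1y^0\bar\phi_h(0)+\iint\bar f_h\bar\phi_h.$$
The functions $\bar\phi_h$, $\partial_t\bar\phi_h$, $\phi_h'$ converge in $L^\infty$ to $\phi$, $\partial_t\phi$, $\phi'$. Hence
$$\iint\big(-y\,\partial_t\phi+c\,y'\phi'+ay\phi\big)=\int_0^1y^0\phi(0)+\iint f\phi.$$
No condition was imposed on $\phi$ at $t=0$ or $t=T$. So $y$ is the weak solution with $y(0)=y^0$, and $y(T)=0$. ∎

## 6. Proof of Theorem 4

We use the fixed-point scheme of [FZ1], including its choice of a short control time. Let $C$ be the constant of Theorem 1, and put $\varepsilon_0=(4C+2)^{-2}$.

**Bounded data.** Suppose that $\|y^0\|_\infty\le R_1$. This part applies to both the discrete and the continuous equation. In the continuous case, $\|\cdot\|$ denotes the $L^2$ norm.

For large $R$ we have $\mu_R:=\max_{|s|\le R}|g(s)|\le\varepsilon_0\log^2R$. Put
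$$T_R=\min\{T,(1+\mu_R)^{-1/2}\},\qquad B_R=e^{C(2+1/T)}R^{2C\sqrt{\varepsilon_0}}\|y^0\|.$$
Let $\mathcal X$ be the closed convex set of all $z$ with $|z|\le R$, in $L^2(0,T_R;H)$ or in $L^2((0,T_R)\times(0,1))$ respectively.

For $z\in\mathcal X$, consider the linear equation with potential $g(z)$ and initial value $y^0$. Let $\Phi(z)$ be the set of its solutions that vanish at $T_R$ and have a control with $\|f\|_\infty\le B_R$. This set is convex. It is nonempty by Theorem 1 or Theorem 3, since $1/T_R\le1/T+1+\sqrt{\mu_R}$.

By the maximum principle, every $y\in\Phi(z)$ satisfies
$$\|y\|_\infty\le e^{\mu_RT_R}(R_1+B_R)\le2R_1e^{C(2+1/T)}R^{(2C+1)\sqrt{\varepsilon_0}}=2R_1e^{C(2+1/T)}R^{1/2}.$$
Fix $R$, independently of the mesh, so large that the right side is at most $R$. Then $\Phi(z)\subset\mathcal X$.

The range of $\Phi$ is relatively compact. This follows from the Arzelà–Ascoli theorem in the discrete case, and from the energy estimate and the Aubin–Lions lemma in the continuous case. The graph of $\Phi$ is closed: if $z_k\to z$ in $\mathcal X$, then $g(z_k)\to g(z)$ in $L^2$, and we can pass to the limit in the equation along a weakly-$*$ convergent subsequence of controls.

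Kakutani's fixed-point theorem in Banach spaces gives $y\in\Phi(y)$. Extend $y$ and its control by zero to $[T_R,T]$. This yields the required solution, with $\|f\|_\infty\le B_R$.

**Discrete data with $\|y^0\|\le R_0$.** First let the system evolve without control. We have $|g(s)|\le C_g(1+|s|)$ and $\|y\|_\infty\le\|y'\|_{L^2}$. Young's inequality then gives
$$\frac d{dt}\|y\|^2+c_0\|y'\|_{L^2}^2\le C_1(1+\|y\|^2)\|y\|^2.$$
So there is $t_1\in(0,T/2]$ such that the solution exists on $[0,t_1]$ and satisfies
$$\|y(t)\|\le2\|y^0\|,\qquad\int_0^{t_1}\|y'\|_{L^2}^2\,dt\le C_2\|y^0\|^2.$$
Here $t_1,C_1,C_2$ depend only on $c_0,g,T,R_0$. At some time $t_2\le t_1$ we therefore have
$$\|y(t_2)\|_\infty\le(C_2/t_1)^{1/2}\|y^0\|.$$
Apply the result for bounded data on $[t_2,t_2+T/2]$, and extend by zero. ∎

## 7. Optimality

Assume $\overline\omega\ne[0,1]$ and $c=1$. The proof of Theorem 3 transfers any mesh-independent cost to the continuous equation. It therefore suffices to bound the continuous observability constant from below.

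**Time.** For $a=0$ and small $T$, the constant is at least $e^{c'/T}$ for some $c'>0$ [M1].

**Potential.** Choose a closed interval $D\subset(0,1)$ of positive length, at distance $\rho>0$ from $\omega$. Let $a=0$ on $D$ and $a=\mu$ elsewhere. The first Dirichlet eigenvalue $\lambda$ of $-\partial_x^2+a$ is at most $\pi^2/|D|^2$. Its normalized eigenfunction satisfies $\|\varphi\|_\infty\le\sqrt\lambda$, and $\varphi''=(\mu-\lambda)\varphi$ outside $D$. For large $\mu$, comparison gives
$$|\varphi|\le\sqrt\lambda\,e^{-\rho\sqrt{\mu-\lambda}}\quad\text{on }\omega.$$
The solution $e^{-\lambda t}\varphi$ then shows that, for fixed $T$ and large $\mu$, the constant is at least $e^{\rho\sqrt\mu/2}$.

**Nonlinearity.** For every $r>2$, there are nonlinearities of size $|y|\log^r|y|$ for which the continuous equation is not null controllable [FZ1]. So the power $2$ in Theorem 4 cannot be increased.

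**Dimension.** Theorem 1 fails for the five-point scheme on a square, by Kavian's example of an eigenvector supported on the diagonal; see [Zu].
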